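\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\p}[1]{\medskip \noindent \emph{#1}.}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\MCG}{\operatorname{Map}}
\newcommand{\PMCG}{\operatorname{PMap}}
\newcommand{\sm}{\smallsetminus}

\newtheorem*{theorem_a}{Theorem A}
\newtheorem*{theorem_b}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Automatic Continuity of Big Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the orientable infinite-type surfaces $S$ for which every homomorphism from $\MCG(S)$ to a separable group is continuous. No assumption is made on the ends or on the boundary, so this answers a question of Mann for all orientable surfaces. The same criterion applies to the stabilizer of any family of closed sets of ends. It therefore contains both Dickmann's classification for pure mapping class groups and the classification of Bestvina--Domat--Rafi for mapping class groups of stable surfaces. For all of these groups, automatic continuity holds exactly when every open subgroup has countable abelianization.
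\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a connected, orientable, second-countable 2-manifold whose fundamental group is not finitely generated. It may have any number of boundary components, compact or not. The \textit{mapping class group} $\MCG(S)$ consists of the orientation-preserving homeomorphisms fixing $\partial S$ pointwise, up to isotopy relative to $\partial S$. It is a Polish group. A topological group has \textit{automatic continuity} if all of its homomorphisms to separable groups are continuous.

Mann \cite{Mann} gave the first infinite-type surfaces for which $\MCG(S)$ has automatic continuity, together with examples for which it does not, and asked for a classification \cite[Question 2.4]{Mann}. Further examples are due to Domat \cite{Domat} and Vlamis \cite{Vlamis}. Two classification theorems are known. Dickmann \cite{Dickmann} treated the pure mapping class group $\PMCG(S)$ of an arbitrary $S$. Bestvina--Domat--Rafi \cite{BDR} treated $\MCG(S)$, and also the homeomorphism group, when $S$ has no boundary and is \textit{stable}. This means that each end has a neighborhood in the end space that is homeomorphic to arbitrarily small neighborhoods of that end. They left the unstable case open. We prove a classification that needs neither stability nor a restriction on the boundary, and that covers pure and full mapping class groups at once.

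\p{Colored mapping class groups} Let $E$ be the space of ends and $\bar S=S\cup E$ the end compactification. Fix any family of closed subsets of $E$, called \textit{colors}, and let
\[G\leq\MCG(S)\]
be the closed subgroup preserving each color. With no colors, $G=\MCG(S)$. If every singleton is a color, then $G=\PMCG(S)$.

Let $B$ be the set of ends in the closure of $\partial S$. These are the \textit{boundary ends}, and $G$ fixes each of them. The other ends are \textit{interior}. A \textit{type} is either a $G$-orbit of interior ends or one extra symbol, the \textit{handle type}. The \textit{limit set} $L_t$ of an orbit $t$ is its set of accumulation points in $E$. The limit set of the handle type is the set of ends accumulated by genus. A type is \textit{discrete} if it is the handle type or an orbit that is discrete as a subspace of $E$.

Adapting a term from \cite{BDR}, we call an interior end \textit{telescoping} if it has a neighborhood basis $D_1\supset D_2\supset\cdots$ of subsurfaces, each bounded by one curve, such that the surfaces $\overline{D_i\setminus D_j}$, $i<j$, are all homeomorphic by color-preserving maps. A puncture is the simplest example.

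\begin{theorem_a}
The group $G$ has automatic continuity if and only if the following conditions hold.
\begin{enumerate}[(i)]
\item Every interior end of discrete type is telescoping.
\item Each clopen set $U\subset E$ contains only finitely many interior ends whose orbit meets $U$ in a finite set.
\item Each clopen neighborhood $U$ of an end $x$ contains a clopen neighborhood $V$ of $x$ with the following property. If $t$ is a discrete type and $L_t\cap U$ is partitioned into two closed sets so that no orbit meets both, then one of the two sets misses $V$.
\item The closure of $\partial S$ in $\bar S$ has finitely many components.
\item Each clopen neighborhood $U$ of a boundary end $x$ contains a clopen neighborhood $V$ of $x$ such that no compact subset of $V\setminus B$ contains a nonempty set $O\cap U$ with $O$ an orbit.
\item The boundary ends that are isolated points of some $L_t$ do not accumulate at a planar end.
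\end{enumerate}
\end{theorem_a}

Conditions (iv)--(vi) are vacuous when $\partial S=\varnothing$. In the language of \cite{Dickmann}, condition (iv) says that there are finitely many compact boundary components and boundary chains. Conditions (i), (iv) and (v) exclude the quasimorphisms used by Domat. Conditions (ii), (iii) and (vi) exclude infinite families of sign, flux and linking homomorphisms, respectively. The proof shows that there are no other obstructions, and this gives an algebraic form of the answer.

\begin{theorem_b}
The following are equivalent: $G$ is Steinhaus; $G$ has automatic continuity; every subgroup of countable index in $G$ is open; every open subgroup of $G$ has countable abelianization.
\end{theorem_b}

\p{Unstable surfaces} Stability is not a necessary condition for automatic continuity.

\begin{corollary}\label{unstable}
There is an unstable surface $S$ without boundary such that $\MCG(S)$ has automatic continuity.
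\end{corollary}

We also settle an example that is left open in \cite[Section 3]{BDR}.

\begin{corollary}\label{stone}
Let $C$ be the Cantor set and $D=\{0\}\cup\{1/n:n\geq1\}$. The group of homeomorphisms of $C\times D$ that preserve each set $C\times\{d\}$ has automatic continuity.
\end{corollary}

\p{Outline} Section \ref{surfaces} develops a change of coordinates principle, and Section \ref{tools} contains the group-theoretic tools. We prove the reverse direction of Theorem A in Section \ref{reverse} and the forward direction, together with Theorem B, in Section \ref{forward}. In Section \ref{extra} we recover the two earlier classifications and prove the corollaries.

The earlier positive results use self-similarity: near an end one finds a sequence of copies of a fixed subsurface converging to that end. An unstable end need not have such sequences. We use two substitutes. First, under (ii), subsurfaces are classified by counting types (Lemma \ref{classify}). This supplies many disjoint copies of a subsurface, although they need not become small. Second, a small mapping class is a product of commutators up to an arbitrarily small error (Lemma \ref{approx}). We copy the successive errors instead of the original element, and these copies do converge (Lemma \ref{swindle}). Near the boundary we must also handle unions of subsurfaces that can be displaced one at a time but not together (Lemma \ref{triangular}).

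\section{Ends and Subsurfaces}\label{surfaces}

A \textit{subsurface} is a closed subset $X\subset S$ that is a 2-manifold with compact frontier and finitely many components. It is a neighborhood of a clopen set of ends $E(X)$. We write $X\sm Y$ for the closure of $X\setminus Y$. For a closed set $X$, let $G_X\leq G$ consist of the classes with a representative supported in $X$. If $X$ is a subsurface, then $G_X$ is closed, and the groups $G_{X\sm K}$, with $K$ a large compact subsurface, form a basis of open subgroups of $G_X$.

A \textit{block} is a subsurface disjoint from $\partial S$, and a \textit{cap} is a connected block with one boundary curve. Any compact open set of interior ends of a connected subsurface $X$ is the end set of a cap in $X$ of genus $0$ or $\infty$. Let $\Gamma_X\leq G_X$ consist of the classes supported in some block in $X$. Equivalently, these have a representative supported in $X$ that is the identity near $B$. A \textit{piece} is a connected subsurface $U$ such that every block in $U$ lies in a cap in $U$. Thus $\Gamma_U$ is the directed union of the groups $G_D$ over the caps $D\subset U$.

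\begin{lemma}\label{pieces}
Assume (iv). There are arbitrarily large compact subsurfaces $K$ such that every component of $S\sm K$ is a noncompact piece.
\end{lemma}

\begin{proof}
Start with any $K$ whose complementary components $U$ are noncompact. The ends of the manifold interior of $U$ are the interior ends in $E(U)$ together with the components of the closure of $\partial U$ in $\bar S$; compare \cite[Section 4]{DickmannB}. By (iv), there are finitely many ends of the second kind. Join them by finitely many disjoint arcs in $U$, and add neighborhoods of the arcs to $K$, so that only one is left. This end has a neighborhood basis whose members are each bounded by one curve, and their complements are caps containing any given block.
\end{proof}

When we work with their mapping class groups, pieces are always taken outside a fixed large compact subsurface. For a disjoint union $X$ of such pieces, $G_X$ is the product of the color-preserving mapping class groups of the components.

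\p{Copies, sums and swaps} We regard the set of ends accumulated by genus as one of the colors. An \textit{isomorphism} is a homeomorphism of surfaces, or of clopen sets of ends, that preserves orientation and colors. Its image is a \textit{copy}. We use Richards' theorem \cite{Richards} in the following form. For connected surfaces of equal genus with compact boundary, an isomorphism of end spaces and an orientation-preserving identification of boundaries are realized by an isomorphism of surfaces.

Disjoint caps $A_1,\dots,A_r$ in a connected subsurface can be joined by bands. A regular neighborhood of the result is a cap, their \textit{sum} $A_1+\dots+A_r$. We also form sums of abstract copies of caps. Given an isomorphism $\psi\colon A\to A'$ of disjoint caps, a \textit{swap} is a homeomorphism supported in $A+A'$ that equals $\psi$ on $A$ and $\psi^{-1}$ on $A'$. Swaps show that two interior ends have the same type if and only if an isomorphism of neighborhoods takes one to the other. In particular, isomorphisms preserve types. Orbits of ends were first studied systematically by Mann--Rafi \cite{MR}.

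\subsection{Counting types}

Let $\mu_t(X)\in\{0,1,\dots,\infty\}$ be the number of ends of type $t$ in $X$, or the genus of $X$ if $t$ is the handle type. Put $\mu(X)=(\mu_t(X))_t$. For a set of ends we use the same notation and omit the handle type. We say that $t$ \textit{occurs} in $X$ if $\mu_t(X)>0$, and that $t$ \textit{is infinite} in $X$ if $\mu_t(X)=\infty$. The latter holds if and only if $E(X)$ meets the closed invariant set $L_t$. An interior end of $X$ is \textit{exceptional} in $X$ if its type is not infinite in $X$. Exceptional ends have discrete type, and (ii) says that each $X$ has finitely many of them.

\begin{lemma}\label{classify}
Assume (ii). Two compact open sets of interior ends with the same $\mu$ are isomorphic. Hence two connected subsurfaces without boundary ends, with the same $\mu$ and the same number of boundary curves, are isomorphic, with any prescribed orientation-preserving boundary values. The same holds for spaces assembled from finitely many copies of such sets or subsurfaces.
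\end{lemma}

\begin{proof}
We claim that if $\mu(A)=\mu(A')$ and $A=A_1\sqcup A_2$ is a clopen partition, then there is a clopen partition $A'=A_1'\sqcup A_2'$ with $\mu(A_i')=\mu(A_i)$. The lemma then follows by Vaught's back-and-forth argument \cite{Pierce}. Indeed, refining the two sides alternately gives matching partitions of mesh tending to zero, and so a homeomorphism that preserves $\mu$ on clopen sets. It preserves colors because they are closed unions of orbits.

Let $T(A)$ be the set of types occurring in $A$. An end whose type lies in $T(A)$ has a neighborhood with a copy in $A$. By compactness, there are clopen sets $C_1,C_2$ covering $A'$ with $T(C_i)=T(A_i)$. Each type in $C_1\cap C_2$ occurs at least twice in $A'$. So $C_1\cap C_2$ is a finite union of clopen sets $P_j$ admitting isomorphisms $\psi_j\colon P_j\to Q_j\subset A'$ with $P_j\cap Q_j=\varnothing$.

Make $C=\bigcup_j(P_j\cup Q_j)$ into a graph by joining each $y\in P_j$ to $\psi_j(y)$. The minimal sets of the Boolean algebra generated by the $P_j$ and $Q_j$ are independent in this graph. Go through them in order, selecting from each the points with no previously selected neighbor. The result is a clopen maximal independent set $I$. No vertex is isolated, so
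\[T(I)=T(C\setminus I)=T(C)\subset T(A_1)\cap T(A_2).\]
Thus $A_1'=I\cup(C_1\setminus C)$ and $A_2'=A'\setminus A_1'$ satisfy $T(A_i')=T(A_i)$.

Each $L_t$ is a union of orbits, so the same types are infinite in $A_i$ and $A_i'$. Counts can therefore be wrong only for the set $J$ of types with $0<\mu_t(A_i)<\infty$ for some $i$, and $J$ is finite by (ii). A type with a wrong count occurs in both parts. Its counts can be corrected by moving finitely many of its points from one part to the other, never removing the last one. Such a point is not in $L_s$ for any $s\in J$, since $L_s$ misses one of the parts. We move it together with a clopen neighborhood that contains no other point with type in $J$ and that has a disjoint copy in each part. This changes neither the sets $T(A_i')$ nor the other counts.
\end{proof}

\subsection{Standard caps}

In this subsection we assume (i) and (ii). A cap $A$ is \textit{idempotent} if every type occurring in $A$ is infinite in $A$. In that case $A\cong A+A$.

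Let $x$ be an interior end of discrete type $t$, with telescoping neighborhoods $D_i$. The surfaces $D_i\sm D_j$ have a common $\mu$, which satisfies $\mu=2\mu$. So $\mu_s(D_i\sm D_j)$ is $\infty$ if $t\subset L_s$ and is $0$ otherwise. By Lemma \ref{classify}, the isomorphism class of $D_i$ depends only on $t$. We call such a cap an \textit{atom} of type $t$. An atom of handle type is a one-holed torus. If $t$ is infinite in $X$, then so is every type occurring in an atom of type $t$.

If $D_i\subset X$, then removing $D_{i+1}$ from $X$ removes one end of type $t$ and changes no other count. Do this at each exceptional end of a cap $D$, and remove the handles if the genus is finite. We obtain
\begin{equation}\label{normal}
D=D^\flat+(\text{finitely many atoms}),
\end{equation}
where $D^\flat$ is idempotent and contains exactly the types that are infinite in $D$. In particular $D\cong D^\flat+D$.

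\begin{lemma}\label{copies}
\begin{enumerate}[(a)]
\item Let $A$ be a sum of caps, all of whose types are infinite in a connected subsurface $X$. Then $X$ contains infinitely many disjoint copies of $A$.
\item Let $A,A'$ be caps in a piece $U$, each disjoint from some copy of itself in $U$. Then any isomorphism $A\to A'$ extends to an element of $\Gamma_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By compactness, some connected block $Y\subset X$ contains an end of every orbit occurring in $A$. A type $t$ that is infinite in $A$ is then infinite in $Y$, because $E(Y)$ meets $L_t$. By (ii), we can enlarge $Y$ so that $\mu(Y)\geq\mu(A)$. For each $t$ with $\mu_t(Y)<\infty$, replace $\mu_t(A)$ small atoms of type $t$ in $Y$ by disks. Then replace one disk by $A$. The result is isomorphic to $Y$ by Lemma \ref{classify}, so $X$ contains a copy of $A$. Apply this to $A+A$ and keep one of the two copies. Its complement satisfies the hypothesis again, so we can repeat.

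(b) Take a cap $D\subset U$ containing all four caps. If $\mu_t(A)=\infty$, then $t$ is infinite in both $D\sm A$ and $D\sm A'$. Otherwise both have count $\mu_t(D)-\mu_t(A)$. Apply Lemma \ref{classify}.
\end{proof}

A cap $A\subset X$ is \textit{thin} in $X$ if every type occurring in $A$ is infinite in $X\sm A$.

\begin{lemma}\label{thin}
Assume also (iv) and (v). Let $U$ be a piece, and let $x\in E(U)$ be a boundary end or an interior end of nondiscrete type. If $V$ is a small enough neighborhood of $x$, then every cap in $V$ is thin in $U$.
\end{lemma}

\begin{proof}
Choose $V$ to contain no exceptional end of $U$, and to be planar if $x$ is planar. Then every type occurring in $V$ is infinite in $U$. We may also assume that no cap in $V$ contains a nonempty set $O\cap E(U)$ with $O$ an orbit. For $x\in B$ this is (v). Otherwise it holds once $V$ has a disjoint copy in $U$. Suppose that $t$ occurs in a cap $A\subset V$ and is not infinite in $U\sm A$. Then $L_t\cap E(U)$ is nonempty and contained in $E(A)$. Since $L_t$ is a union of orbits, this is a contradiction.
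\end{proof}

\p{Shifts} Let $t$ be a discrete type. A \textit{$t$-ray} is a properly embedded half-infinite strip in the interior of $S$, with a periodic sequence of disks replaced by atoms of type $t$. It converges to a point of $L_t$. Every point of $L_t$ is the limit of a $t$-ray: run a strip through a sparse sequence of atoms converging to it. Rays with different limits become disjoint after truncation. Joining two disjoint $t$-rays by a band gives a bi-infinite strip. The associated \textit{$t$-shift} is supported in this strip and translates each atom to the next. For the handle type, these are the handle shifts of Patel--Vlamis \cite{PV}.

\section{Tools}\label{tools}

\subsection{Automatic continuity}

A subset of a group is \textit{countably syndetic} if the group is covered by countably many of its left translates. A topological group is \textit{Steinhaus} with constant $k$ if $W^k$ is a neighborhood of the identity for each symmetric countably syndetic set $W$. Steinhaus groups have automatic continuity \cite[Proposition 2]{RS}. Automatic continuity in turn makes every subgroup of countable index open, as one sees from the action on cosets. This last property is the \textit{small index property}, and it passes to open subgroups.

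\begin{lemma}\label{baire}
Let $H$ be a Polish group that has the small index property or has countable abelianization. Then for some $p$, the products of $p$ commutators form a neighborhood of the identity. In particular, $H$ has countable abelianization.
\end{lemma}

\begin{proof}
Suppose $[H,H]$ is meager. By Mycielski's theorem \cite[19.1]{Kechris}, the abelianization has cardinality $\mathfrak c=2^{\aleph_0}$. It then has an independent subset of that size, and so $2^{\mathfrak c}$ homomorphisms to $\Q/\Z$. At most $\mathfrak c$ of these have open kernel, since $H$ is separable. This contradicts either hypothesis. Hence, for some $q$, the analytic set of products of $q$ commutators is nonmeager. Pettis' theorem \cite[9.9]{Kechris} gives the result with $p=2q$.
\end{proof}

\subsection{Layered elements}

Let $W\subset G$ be symmetric and countably syndetic. The next lemma is the diagonal argument of Rosendal--Solecki \cite{RS}, in the form used in \cite{Rosendal,Mann}.

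\begin{lemma}\label{diagonal}
Let $X_1,X_2,\dots$ be a locally finite sequence of disjoint closed subsets of $S$. For some $n$, every commutator of two elements of $G_{X_n}$ lies in $W^8$.
\end{lemma}

\begin{proof}
Work with homeomorphisms, and write $G=\bigcup_n g_nW$. Consider products $\prod_m a_m$ with $a_m$ supported in $X_m$. For some $n$, every $a_n$ is the $n$th factor of such a product lying in $g_nW$. Otherwise, the product of one counterexample for each $n$ would lie in no translate. Dividing by a product in $g_nW$ with trivial $n$th factor, we may replace $g_nW$ by $W^2$.

Now index the sets by $\N^2$. Apply this observation to the unions of the rows, and then to the sets in the chosen row, obtaining a set $X$. Let $a,b$ be supported in $X$. Some $a'\in W^2$ agrees with $a$ on the whole row, and some $b'\in W^2$ supported in the row agrees with $b$ on $X$. Then $[a,b]=[a',b']$.
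\end{proof}

A block $Z\subset Y$ is \textit{$k$-displaceable} in $Y$ if $Z,f(Z),\dots,f^k(Z)$ are pairwise disjoint for some color-preserving $f$ supported in $Y$. Let $N$ be a neighborhood of a closed set $R\subset E$. An element $\prod_k c_k$ is \textit{$(N,R)$-layered} if there are blocks $Z_k\subset Y_k\subset N$ such that
\begin{itemize}
\item the $Y_k$ are disjoint, form a locally finite family, and have no ends in $R$;
\item $Z_k$ is $k$-displaceable in $Y_k$, and $c_k$ is a single commutator in $G_{Z_k}$.
\end{itemize}
A layered element is itself a commutator in $G_N$. The pigeonhole step below is a variant of the one in \cite{Mann,Dickmann}, with difference sets in place of Sierpi\'nski's almost disjoint families.

\begin{lemma}\label{layered}
Each closed set $R\subset E$ has a neighborhood $N$ such that all $(N,R)$-layered elements lie in $W^{20}$.
\end{lemma}

\begin{proof}
There is an $N$ such that $W^8$ contains every commutator in $G_Z$, for every block $Z\subset N$ with no ends in $R$. Otherwise we could choose a disjoint, locally finite sequence of counterexamples approaching $R$, contrary to Lemma \ref{diagonal}. So if $\prod c_k$ is $(N,R)$-layered, then $\prod_{k<n}c_k\in W^8$ for all $n$. It remains to put some tail in $W^{12}$.

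Let $f_k$ displace $Z_k$. Choose disjoint infinite sets $I_1,I_2,\dots$ of powers of $2$. The sets $\Delta_r$ of positive differences of elements of $I_r$ are pairwise disjoint. Put
\[X_r=\bigcup_k\ \bigcup_{j\in\Delta_r,\ j\leq k}f_k^j(Z_k),\]
and fix an $r$ given by Lemma \ref{diagonal}. Let $n_k=|I_r\cap[1,k]|$. For $\alpha\in(0,1)$, let $a_\alpha(k)$ be the $\lceil\alpha n_k\rceil$th element of $I_r$, or $0$ if $n_k=0$. Set $u_\alpha=\prod_kf_k^{a_\alpha(k)}$. Two of these elements lie in one translate of $W$, so $w=u_\alpha^{-1}u_\beta\in W^2$ for some $\alpha<\beta$. For large $k$ we have $a_\beta(k)-a_\alpha(k)\in\Delta_r$, and so $w(Z_k)\subset X_r$. Thus $w$ conjugates a tail of $\prod c_k$ into $W^8$.
\end{proof}

\subsection{Commutators in thin caps}

Assume (i) and (ii). The first lemma is the trick of Burago--Ivanov--Polterovich \cite{BIP}.

\begin{lemma}\label{bip}
Let $Q$ be a thin cap in a connected subsurface $X$, let $c\in[G_Q,G_Q]$, and let $k\in\N$. Then $c$ is a product of two commutators in $G_Z$, for some cap $Z$ that is $k$-displaceable in a cap in $X$.
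\end{lemma}

\begin{proof}
Write $c=c_1\cdots c_m$ as a product of commutators. By Lemma \ref{copies}, there are $k+1$ disjoint sums of $m+1$ copies of $Q$, with $Q$ itself among the summands. Let $Z$ be the sum containing $Q$. Disjoint isomorphic caps can be cyclically permuted, so $Z$ is $k$-displaceable, and some $f\in G_Z$ cyclically permutes the summands of $Z$. With $e=\prod_{j=0}^{m-1}f^j(c_{j+1}\cdots c_m)f^{-j}$, we have
\[c=(efe^{-1}f^{-1})\prod_{j=1}^mf^jc_jf^{-j}.\]
The last product is one commutator, since its factors have disjoint supports.
\end{proof}

A sum of thin caps need not be thin, as it may contain an entire orbit. The next lemma gets around this.

\begin{lemma}\label{triangular}
Let $D_1,\dots,D_b$ be disjoint caps, each thin in a piece $U$, and let $c_j\in[G_{D_j},G_{D_j}]$. Then $c=c_1\cdots c_b$ is a product of three elements, each lying in $[G_Q,G_Q]$ for some thin cap $Q$ in $U$.
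\end{lemma}

\begin{proof}
Form nested caps $P_b=D_b$ and $P_j=D_j+P_{j+1}$. Call a type \textit{scarce} if it occurs in $P_1$ and is not infinite in $U\sm P_1$. A scarce type $t$ is infinite in $U$, so $L_t$ contains an end $y$ of some $D_j$. The orbit of $y$ lies in $L_t$ and so misses $U\sm P_1$. As $D_j$ is thin, this orbit meets some other $D_l$. If $A$ is a small cap about $y$, then $t$ occurs in $A^\flat$, and all types of $A^\flat$ are infinite in both $D_j$ and $D_l$.

By (ii), the interior ends whose type is infinite in $U\sm P_1$ form an open set. So the ends of $P_1$ of scarce type form a compact set. We therefore get finitely many idempotent caps $A_s$, in which all scarce types occur, and indices $j_s<l_s$ such that the types of $A_s$ are infinite in $D_{j_s}$ and $D_{l_s}$.

Choose copies $A_s^1\subset D_{j_s}$ and $A_s^2,\dots,A_s^5\subset D_{l_s}$ of $A_s$, all disjoint. Form $A_s^2+A_s^3$ inside $D_{l_s}$. Join it to $A_s^1$ by a band that crosses $\partial P_j$ once for $j_s<j\leq l_s$ and misses the other $\partial P_j$, and call the resulting cap $Q_s$. Running the bands in parallel through each $P_j\sm P_{j+1}$, we make the $Q_s$ disjoint from one another and from all the caps $A^4_{s'}$ and $A^5_{s'}$. Since $A_s$ is idempotent, some $f_s$ supported in $Q_s$ pushes the parallel arcs $Q_s\cap\partial P_j$ inward across $A_s^2$. Let $\bar f_s$ be a copy of $f_s$ supported in $A_s^4\cong Q_s$, and put $f=\prod_sf_s\bar f_s^{-1}$. Then
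\[f(P_j)\subset P_j\quad\text{for all }j,\qquad A_s^2\subset P_{l_s}\setminus f(P_{l_s}).\]
Moreover $f\in[G_Q,G_Q]$ for $Q=\sum_s(Q_s+A_s^4)$. We take $Q$ disjoint from the $A_s^5$, so that it is thin.

The caps $f^{j-1}(D_j)$ are disjoint and lie in $P_1$. They also miss each $f^{l_s-2}(A_s^2)$, because this cap lies outside $f^{l_s-1}(P_{l_s})$ and inside $f^{j-1}(P_{j+1})$ for all $j<l_s$. So their sum $Q'$ is thin, and $c'=\prod_jf^{j-1}c_jf^{1-j}$ lies in $[G_{Q'},G_{Q'}]$.

Finally, let $a_k=\prod_{j\leq k}f^{j-1}c_jf^{1-j}$ and $e_k=f^{k-1}(c_{k+1}\cdots c_b)f^{1-k}$. These have disjoint supports. Hence $a_ke_kf=e_ka_kf$ is conjugate in $\Gamma_U$ to $a_kfe_k=a_{k+1}e_{k+1}f$. It follows that $cf=uc'fu^{-1}$ for some $u\in\Gamma_U$, so $c=(uc'u^{-1})(ufu^{-1})f^{-1}$.
\end{proof}

\subsection{Fragmentation}

At telescoping ends we use fragmentation and an Eilenberg swindle, as in \cite{BDR}.

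\begin{lemma}\label{telescope}
Assume (i) and (ii). Let $N$ be a neighborhood of an interior end $x$ of discrete type. There is a cap $V$ about $x$ such that every element of $G_V$ is a product of four $(N,\{x\})$-layered elements, and hence of four commutators in $G_N$.
\end{lemma}

\begin{proof}
Take telescoping neighborhoods with $D_1\subset N$, and let $V=D_2$. A \textit{ring} is the region between two nested caps about $x$ in $D_1$. It is \textit{full} if it is isomorphic to $D_1\sm D_2$. By Lemma \ref{classify}, a ring containing a full ring is full, and a full ring can be cut into any number of full rings. A \textit{chain} is a sequence of disjoint full rings in $V$ converging monotonically to $x$, with full rings as the gaps between them.

Let $g$ be supported in $V$. It fixes $x$, the only end of its type in $V$. So there are a chain $(A_k)$ and full rings $C_k\subset A_k$ such that both $C_k$ and $g(C_k)$ lie in $A_k$ and cut it into three full rings. Choose $h_k$ supported in $A_k$ and equal to $g$ on $C_k$, and let $h=\prod h_k$. Both $h$ and $h^{-1}g$ are supported on chains.

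It remains to write an element $\prod g_k$ supported on a chain $(A_k)$ as a product of two layered elements. Cut each gap, and the ring in $D_1$ preceding $A_1$, into five full rings. Take the ring spanned by $A_k\cup A_{k+1}$. Extend it on each side by one of these fifths to get $Z_k$, and by two to get $Y_k$. Then $Y_k\cap Y_{k+2}=\varnothing$. Subdividing further shows that $Z_k$ is $m$-displaceable in $Y_k$ for every $m$. Choose $\sigma_k$ supported in $Z_k$ with $\sigma_k(A_k)=A_{k+1}$.

For $e_k$ supported in $A_k$, put $c_k=e_k\sigma_ke_k^{-1}\sigma_k^{-1}$. The element $\prod_{k\text{ odd}}c_k\prod_{k\text{ even}}c_k$ equals $e_1$ on $A_1$. On $A_k$ for $k>1$, it is the product, in one order or the other, of $e_k$ and $\sigma_{k-1}e_{k-1}^{-1}\sigma_{k-1}^{-1}$. So we can choose the $e_k$ recursively to obtain $\prod g_k$.
\end{proof}

At boundary ends, the corresponding step is the following approximation.

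\begin{lemma}\label{dense}
Assume (ii). Let $V$ be a connected subsurface such that $E(V)$ has the property in (iii) relative to some clopen set containing it. Then $\Gamma_V$ is dense in $G_V$.
\end{lemma}

\begin{proof}
Let $g$ be supported in $V$, and let $K\subset V$ be a large compact subsurface containing the frontier of $V$. Let $P$ range over the components of $V\sm K$. Consider neighborhoods $N$ of $B\cap E(V)$ that miss $K\cup gK$, have a boundary end in each component, and leave every $P\sm N$ and $gP\sm N$ connected. There are arbitrarily small such $N$, since connectedness can be restored by drilling arcs out of $N$.

Since $g$ fixes $B$ and $\partial S$, we have $N\cap P=N\cap gP$ and $\partial S\cap P=\partial S\cap gP$. So the boundaries of $P\sm N$ and $gP\sm N$ are identified by the map that is $g$ along $K$ and the identity elsewhere. We will show that $\mu(P\sm N)=\mu(gP\sm N)$ for small $N$. Lemma \ref{classify} then gives an element of $\Gamma_V$ equal to $g$ on $K$.

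The symmetric difference of $E(P)$ and $E(gP)$ is a compact set of interior ends. Once $N$ misses this set and its images under $g^{\pm1}$, the same orbits occur in $P\sm N$ and $gP\sm N$, and so the same types are infinite in them. By (ii), only finitely many counts differ. Shrinking $N$ adds the same ends to both sides. So it suffices to obtain equality, for all small $N$, for one discrete type $t$ at a time.

If $L_t\cap E(P)$ contains an interior end, both counts are eventually infinite. If it is empty, both eventually equal the finite number $\mu_t(P)$. In the remaining case it is a nonempty set of fixed points, clopen in $L_t$, so by (iii) it is all of $L_t\cap E(V)$. Then $\mu_t(V\sm N)$ is finite, and all other components of $V\sm K$ fall under the second case. Equality for $P$ follows by subtraction. For the handle type, one subtracts Euler characteristics after filling in the ends of $V\sm N$.
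\end{proof}

\subsection{Local perfectness}

In this subsection we assume (i)--(vi). We use two known results. The mapping class group of a compact surface is generated by Dehn twists, and it is perfect in genus at least three \cite{FM}. For a surface with compact boundary, Dehn twists and handle shifts generate a dense subgroup of the pure mapping class group \cite[Theorem 4]{PV}; see also \cite{APV,DickmannB}.

\begin{lemma}\label{approx}
Let $U$ be a piece, and let $x\in E(U)$ be a boundary end or an interior end of nondiscrete type. Then $G_V\subset\overline{[\Gamma_U,\Gamma_U]}$ for some neighborhood $V$ of $x$.
\end{lemma}

\begin{proof}
If $x$ is planar, use (vi) to shrink $U$ so that it is planar and no boundary end of $U$ other than $x$ is isolated in any $L_t$. Choose pieces $V\subset V_1\subset V_2\subset U$ about $x$, each satisfying (iii) and Lemma \ref{thin} relative to the next. By Lemma \ref{dense}, it suffices to treat $G_D$ for a cap $D\subset V$.

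Take an arbitrarily large $K$ as in Lemma \ref{pieces}, containing the frontiers of all these subsurfaces. Let $P$ range over the components of $U\sm K$. Let $\chi$ be the quotient map from $\Gamma_U$ to its abelianization modulo the images of all the $\Gamma_P$, written additively. It suffices to show that $\chi(G_D)=0$. Lemma \ref{copies} gives the following principle.
\begin{itemize}
\item[$(*)$] If all types of a cap $Q\subset V_2$ are infinite in one component $P$, then $\chi(G_Q)=0$.
\end{itemize}
A type $t$ occurring in $V_2$ is infinite in $U$, and hence in some $P$. So $(*)$ applies to any sum of atoms of a single type.

\p{Step 1: $\chi$ kills the compactly supported classes in $V_1$} If $x$ is not planar, this holds because $U$ has infinite genus. Suppose $U$ is planar, so that every curve in $V_1$ bounds a cap in $V_1$. Let $A$ be a sum of copies of caps in $V_2$. Take a copy of $A$ in $U$ that is disjoint from another copy, and let $\tau(A)$ be the value of $\chi$ on its boundary twist. This is well defined by Lemma \ref{copies}. The lantern relation says exactly that
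\[\beta(A,A')=\tau(A+A')-\tau(A)-\tau(A')\]
is additive in each variable. So $\beta(A,\cdot)=0$ whenever $A+C\cong C$ for some cap $C\subset V_2$. This applies to idempotent $A$.

Let $A\subset V_1$ be an atom of type $t$. Then $L_t\cap E(V_2)\neq\varnothing$. If this set contains an interior end, we can take $C$ to be a cap about that end. Otherwise (iii) forces it to be a single boundary end. This end is isolated in $L_t$, so it is $x$. If $A$ and $A'$ are both atoms of this last kind, then $\beta(A,A')=0$ by $(*)$, applied to the component containing $x$.

By \eqref{normal}, $\tau$ is therefore additive on sums of caps in $V_1$. So it vanishes on idempotent caps. It vanishes on atoms by $(*)$, and hence on all caps in $V_1$.

\p{Step 2: $\chi$ kills the swaps in $V_1$} Outside a compact set, a cap is a disjoint union of atoms and idempotent caps, each contained in some $P$. By Step 1, it suffices to consider a swap of such a cap $A$ with a copy $A'$. Now $(*)$ applies to $A+A'$.

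\p{Step 3: $\chi$ kills the shifts in $D$} Fix a discrete type $t$. For disjoint $t$-rays $\rho,\rho'$ in $V_1$ converging to interior ends, let $s(\rho,\rho')$ be the value of $\chi$ on a shift in $V_1$ from $\rho$ to $\rho'$. This does not depend on the joining band, is unchanged by truncating the rays, and satisfies
\[s(\rho,\rho')+s(\rho',\rho'')=s(\rho,\rho'').\]
Indeed, in each case the two maps being compared differ by compactly supported classes and a map permuting finitely many atoms. These are killed by Steps 1 and 2 and $(*)$. If both rays converge to ends of one $P$, then $s(\rho,\rho')=0$.

Form a graph whose vertices are the components $P\subset V_1$ meeting $L_t$. Join two of them if some orbit in $L_t$ meets both. By (iii), the vertices contained in $V$ lie in one component of this graph. For an edge $PP'$, choose isomorphic caps $A\subset P$ and $A'\subset P'$ about points of the common orbit. Replacing them by $A^\flat$ and $A'^\flat$, we may assume that they are idempotent. Each then contains infinitely many points of $L_t$. By $(*)$ applied to $A+A'$, we have $s(\rho,\rho')=0$ for rays $\rho\subset A$ and $\rho'\subset A'$. Given two rays in $D$, follow a path in the graph, choosing such intermediate rays with distinct limits. Adding the values of $s$ gives zero.

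\p{Step 4: the action on ends} The restriction of $\chi$ to $G_D$ is continuous. By Steps 1 and 3 it kills the pure mapping class group of $D$. So it descends to the group of automorphisms of the colored space $E(D)$. Let $E_1,\dots,E_n$ be the end sets of the components $P\subset D$. Then $\chi$ kills each automorphism preserving every $E_i$.

A \textit{transfer} of a clopen set $A\subset E_i$ to $E_j$, $j\neq i$, is an automorphism that maps $E_i\setminus A$ onto $E_i$, maps $E_j\cup A$ onto $E_j$, and preserves the other $E_k$. The types of $A$ are then infinite in $E_i$ and $E_j$. Two transfers of isomorphic sets from $E_i$ to $E_j$ differ by composition on both sides with maps preserving every $E_k$. So they have the same value of $\chi$.

If $A$ is the end set of an atom, one such transfer is induced by a shift, so this value is zero. If $A$ is idempotent, take disjoint copies $A_1,A_2\subset E_i$ and $A_3\subset E_j$. One such transfer maps $A_1$ onto $A_1\cup A_2$ and $A_2\cup A_3$ onto $A_3$, and fixes everything else. Its value is zero by $(*)$.

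Now let $g$ be any automorphism. After composing with swaps, we may assume that $g$ fixes the finitely many ends that are exceptional in some $E_i$. Put $A_{ij}=E_i\cap g^{-1}E_j$. For $i\neq j$, all types of $A_{ij}$ are infinite in both $E_i$ and $E_j$. By \eqref{normal}, we can write $A_{ij}=A_{ij}'\sqcup A_{ij}''$ so that each type infinite in $A_{ij}$ is infinite in both halves. Split each half into an idempotent set and atoms.

Pass from the partition $(E_i)$ to the partition $(g^{-1}E_i)$ by moving these sets one at a time from part $i$ to part $j$. Move all subsets of the $A_{ij}'$ first. At every stage, part $i$ contains $A_{ii}$ together with either all the $A_{ij}''$ or all the $A_{ji}'$. So the types infinite in $E_i$ remain infinite in part $i$. The other types occur in part $i$ only within $A_{ii}$, so their counts do not change. By Lemma \ref{classify}, some automorphism $g_k$ carries the $k$th partition to $(E_i)$. We take the first $g_k$ to be the identity and the last to be $g$. Each $g_{k+1}g_k^{-1}$ is a transfer of an atom or of an idempotent set, so $\chi(g)=0$.
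\end{proof}

Next we remove the closure.

\begin{lemma}\label{swindle}
If $D$ is a thin cap in a cap $U$, then $\overline{[G_D,G_D]}\subset[G_U,G_U]$.
\end{lemma}

\begin{proof}
Call $(g,D,U)$ a \textit{node} if $D$ is a thin cap in the cap $U$ and $g\in\overline{[G_D,G_D]}$. We assign to each node finitely many nodes, its children.

Choose a copy $D^*\subset U\sm D$ of $D$ such that the types of $D$ are still infinite in $U\sm(D\cup D^*)$. Let $g^*\in G_{D^*}$ be the copy of $g$. Choose a compact $K$, as large as we wish, such that $D^*\sm K$ is a union of disjoint caps $P$. Let $y$ be an end of some $P$. If $y$ has discrete type, Lemma \ref{telescope} gives a neighborhood $V_y$ with $G_{V_y}\subset[G_{D^*},G_{D^*}]$. Otherwise Lemmas \ref{thin} and \ref{approx} give caps $V_y\subset D_y\subset U_y\subset P$ about $y$ such that $U_y$ is thin in $P$, $D_y$ is thin in $U_y$, and $G_{V_y}\subset\overline{[G_{D_y},G_{D_y}]}$.

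Finitely many of the $G_{V_y}$ generate an open subgroup of $G_{D^*}$. So modulo $[G_{D^*},G_{D^*}]$, the element $g^*$ equals a product $g_1^*\cdots g_r^*$ with $g_i^*\in G_{V_{y_i}}$ and each $y_i$ of nondiscrete type. By Lemma \ref{copies}, there are copies $(g_i,D_i,U_i)$ of the nodes $(g_i^*,D_{y_i},U_{y_i})$ with the $U_i$ pairwise disjoint and contained in $D^*\sm K$. These are the children.

Let $Y$ be the connected block formed from $U\sm D^*$, the $D_i$, and bands joining the $D_i$ to $\partial D^*$. A sum $Q=D+D_1+\dots+D_r$ in $Y$ is thin in $Y$. A swap in $Q$ conjugates $g_i$ to the copy of $g_i^*$ in $D$. Hence $g(g_1\cdots g_r)^{-1}\in[G_Q,G_Q]$. By Lemma \ref{bip}, this element is a product of two commutators in $G_Y$.

Start with one node $(g,D,U)$ and iterate. In generation $n$, choose $K$ to contain all earlier bands and the $n$th term of a compact exhaustion. Let $h_n$ be the product of the group elements of generation $n$, and let $Y_n$ be the union of its disjoint blocks $Y$. Then $h_nh_{n+1}^{-1}$ is a product of two commutators in $G_{Y_n}$. The $h_n$ have disjoint supports, and the $Y_n$ form a locally finite family. The grandchildren of a node lie in the caps $D_i^*\subset U_i\sm D_i$ and miss its bands. So $Y_n\cap Y_m=\varnothing$ for $m\geq n+2$. Therefore
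\[g=h_0=\prod_{n\text{ even}}h_nh_{n+1}^{-1}\prod_{n\text{ odd}}h_nh_{n+1}^{-1}\]
is a product of four commutators in $G_U$.
\end{proof}

\begin{proposition}\label{perfect}
For every block $X$, some open subgroup of $G_X$ consists of products of eight commutators in $G_X$.
\end{proposition}

\begin{proof}
Let $Q$ be a cap. By Lemmas \ref{thin}, \ref{telescope}, \ref{approx} and \ref{swindle}, each end of $Q$ has a neighborhood $V$ with $G_V\subset[G_Q,G_Q]$. By compactness, $[G_Q,G_Q]$ is open in $G_Q$.

Outside a compact set, $X$ is a disjoint union of caps, so we may assume that $X$ is a cap. By \eqref{normal}, it is a sum of two copies $Q_1,Q_2$ of $X^\flat$ and some atoms. Each $Q_i$ is thin in $X$, so by Lemma \ref{bip} an open subgroup of $G_{Q_i}$ consists of products of two commutators in $G_X$. Lemma \ref{telescope} handles all the atoms simultaneously with four more.
\end{proof}

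\section{Proof of Main Results}

\subsection{Reverse direction of Theorem A}\label{reverse}

Assume (i)--(vi). We begin with the boundary ends.

\begin{proposition}\label{boundary}
Every neighborhood $N$ of $B$ contains a neighborhood $M$ of $B$ such that each element of $G_M$ is a product of twelve $(N,B)$-layered elements.
\end{proposition}

\begin{proof}
We use only neighborhoods of $B$ that are disjoint unions of pieces, each containing a boundary end. Write $N'\Subset N$ if every component $V$ of $N'$ lies in a component $U$ of $N$ for which the conclusions of Lemmas \ref{thin} and \ref{approx} hold. By compactness of $B$, this is true of all small enough $N'$. Choose $M=N_0''\Subset N_0'\Subset N_0\subset N$, and let $g_0\in G_M$.

We construct neighborhoods $N_k''\Subset N_k'\Subset N_k\subset N_{k-1}''$ shrinking to $B$, elements $g_k\in G_{N_k''}$, and blocks $Y_k\subset N_k$. Given $g_k$, choose the next three neighborhoods so that $N_{k+1}$ misses $Y_{k-1}\cup g_k^{-1}(Y_{k-1})$, where $Y_{-1}=\varnothing$.

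By Lemma \ref{approx}, $g_k$ is the product of an element of $[\Gamma_{N_k'},\Gamma_{N_k'}]$ and an element of $G_{N_k'}$ as close to the identity as we wish. The latter is the product of an element supported in a fixed block with end set $E(N_k')\setminus E(N_{k+1}'')$ and an element $g_{k+1}\in G_{N_{k+1}''}$. Applying Proposition \ref{perfect} to this block, we can arrange that
\[g_k=c_kg_{k+1},\qquad c_k\in[\Gamma_{N_k'},\Gamma_{N_k'}].\]
Thus $c_k$ is a product of elements of groups $[G_D,G_D]$, with one cap $D$ in each component of $N_k'$. Each $D$ is thin in the component of $N_k$ containing it. Apply Lemmas \ref{triangular} and \ref{bip} in every component of $N_k$. This writes $c_k$ as a product of six commutators, each taken in a block that is $(k+1)$-displaceable in a common block $Y_k\subset N_k$. The induction is complete.

Put $d_k=g_{k+1}^{-1}c_kg_{k+1}$, so that $g_k=c_kg_{k+1}=g_{k+1}d_k$. Using these two expressions alternately, we get
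\[g_0=c_0c_2\cdots c_{2k}\;g_{2k+2}\;d_{2k+1}\cdots d_3d_1.\]
Both $Y_k$ and $g_{k+1}^{-1}(Y_k)$ lie in $N_k\setminus N_{k+2}$, and $g_k\to1$. Hence $g_0=\prod_kc_{2k}\prod_kd_{2k+1}$, and each of these two factors is a product of six layered elements.
\end{proof}

\begin{proposition}\label{steinhaus}
If (i)--(vi) hold, then $G$ is Steinhaus with constant $456$.
\end{proposition}

\begin{proof}
Let $W$ be symmetric and countably syndetic. By the Baire category theorem, the closure of $W^2$ contains some $G_{S\sm K}$. We may assume that the components $U_1,\dots,U_n$ of $S\sm K$ are pieces. Let $F$ be the finite set of ends that are exceptional in some $U_i$.

By Lemma \ref{layered} and Proposition \ref{boundary}, $B$ has a neighborhood $M$ with $G_M\subset W^{240}$. By Lemma \ref{layered} and Lemma \ref{telescope}, applied at all points of $F$ simultaneously, $F$ has a neighborhood $M'$ with $G_{M'}\subset W^{80}$.

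The ends of $U_i$ outside $M\cup M'$ form the end set of a cap $D_i\subset U_i$ of genus $0$ or $\infty$. All types of $D_i$ are infinite in $U_i$. Write $D_i=Q_i+Q_i'$ with $Q_i\cong D_i^\flat$ and $Q_i'\cong D_i$. Both summands are thin in $U_i$. Let $Q=\bigcup Q_i$ and $Q'=\bigcup Q_i'$.

By Lemma \ref{copies}, there are disjoint blocks $Q^1,Q^2,\dots$, each the image of $Q$ under an element of $G_{S\sm K}$. For a compact exhaustion $(K_k)$, the sets $Q^k\sm K_k$ form a locally finite family. So Lemma \ref{diagonal} and Proposition \ref{perfect} give a $k$ such that $W^{64}$ contains an open subgroup of $G_{Q^k}$. By density, some element of $W^2$ conjugates $G_Q$ to $G_{Q^k}$. Hence $W^{68}$ contains an open subgroup $H$ of $G_Q$. Likewise it contains an open subgroup $H'$ of $G_{Q'}$.

Every end lies in $M$, $M'$, $Q$ or $Q'$. So $G_MG_{M'}HH'$ is a neighborhood of the identity, and it is contained in $W^{456}$.
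\end{proof}

\subsection{Forward direction of Theorem A}\label{forward}

We use the following consequence of the work of Bestvina--Bromberg--Fujiwara. It was brought to infinite-type surfaces by Domat \cite{Domat}; see also Horbez--Qing--Rafi \cite{HQR}.

\begin{lemma}\label{quasi}
Let $\Sigma$ be a surface without boundary, and let $K\subset\Sigma$ be an essential connected finite-type subsurface that carries pseudo-Anosov maps. Suppose that $H\leq\MCG(\Sigma)$ contains the Dehn twists in $K$, and that no $hK$ with $h\in H$ can be isotoped off $K$. Then some homogeneous quasimorphism on $H$ is nonzero on a product of these twists.
\end{lemma}

\begin{proof}
Distinct translates of $K$ are neither disjoint nor nested, so subsurface projections between them are defined and satisfy the axioms of \cite{BBF}. Hence $H$ acts on a hyperbolic graph in which the curve graphs of the translates are convex and have uniformly bounded projections to one another. By \cite{BF}, some product of twists is a pseudo-Anosov map of $K$ with no nontrivial power conjugate to its inverse. As in \cite[Proposition 2.7]{BBFscl}, this element satisfies the condition WWPD. By \cite[Corollary 3.2]{BBFscl}, some quasimorphism is unbounded on its powers.
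\end{proof}

\begin{proposition}\label{necessary}
If every open subgroup of $G$ has countable abelianization, then (i)--(vi) hold.
\end{proposition}

\begin{proof}
A homogeneous quasimorphism vanishes on any subgroup on which commutator length is bounded. So Lemma \ref{baire} gives the following.
\begin{itemize}
\item[$(\dagger)$] For each open subgroup $H$ and each end $x$, there is a connected neighborhood $V$ of $x$ such that $G_V\subset[H,H]$ and all homogeneous quasimorphisms on $H$ vanish on $G_V$.
\end{itemize}
Let $\Sigma$ be the interior of $S$. Its ends are the interior ends of $S$ and the components of the closure of $\partial S$. We deduce a second statement.
\begin{itemize}
\item[$(\ddagger)$] No open subgroup $H$ preserves each term of a sequence of disjoint nonempty closed sets of ends of $\Sigma$ that converges in $\bar S$ to an end.
\end{itemize}
Otherwise, six of the sets lie in the interior of the neighborhood $V$ from $(\dagger)$. Choose an essential planar subsurface $K\subset V\cap\Sigma$, with six boundary curves or punctures, that separates them from one another. Each $hK$ with $h\in H$ also separates them. A connected subsurface disjoint from $K$ leaves five of them on the same side. So Lemma \ref{quasi} applies and contradicts $(\dagger)$.

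\p{Conditions (iv) and (v)} Only finitely many components of the closure of $\partial S$ meet a given compact subset of $S$. So if (iv) fails, a sequence of them converges to an end, contrary to $(\ddagger)$. If (v) fails for $x$ and $U$, the closures of suitable sets $O\cap U$ are disjoint and converge to $x$. This contradicts $(\ddagger)$ for the stabilizer of $U$.

\p{Condition (ii)} Here we use signs, as in Mann's example \cite{Mann}. Suppose that the exceptional ends of $U$ accumulate at $x$. Apply $(\dagger)$ to the stabilizer $H$ of $U$. The group $G_V$ acts by even permutations on each finite set $O\cap U$. So each of these sets has at most one point in $E(V)$, since otherwise a small swap would act as a transposition. The stabilizer of $E(V)$ thus fixes a sequence of distinct interior ends converging to $x$, contrary to $(\ddagger)$.

\p{Condition (i)} Let $x$ be an interior end of discrete type that is not a puncture. Choose a basis of small caps $D_1\supset D_2\supset\cdots$ at $x$, containing no other end of its type. Fix $i$, and let $H$ be the stabilizer of $D_i$. This is an open subgroup fixing $x$.

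For $i<j<k$, choose $K\subset D_j$ as in Lemma \ref{quasi}, containing $\partial D_j$ and $\partial D_k$. If $j$ is large, that lemma and $(\dagger)$ give an $h$ preserving $D_i$ with $hK\cap K=\varnothing$. Disjoint curves separating $x$ from $\partial D_i$ are linearly ordered. So, after possibly inverting $h$, we have $hD_j\subset D_k\subset D_j$. It follows that
\[\mu(D_j)=\mu(D_k),\qquad\mu(D_i\sm D_j)=\mu(D_i\sm D_k).\]
Letting $k\to\infty$ in the second equation shows that, for large $j$, $\mu(D_i\sm D_j)$ is $\mu(D_i)$ with the end $x$ omitted. By the first equation, this is independent of $i$ for large $i$. After passing to a subsequence, all $D_i\sm D_j$ have the same $\mu$. We have already proved (ii), so Lemma \ref{classify} shows that $x$ is telescoping.

\p{Condition (iii)} We use flux homomorphisms, as in Aramayona--Patel--Vlamis \cite{APV}. Apply $(\dagger)$ to the stabilizer $H$ of $U$. Suppose that $L_t\cap U=L\sqcup L'$ is a partition as in (iii) and that both sets meet $E(V)$. Then $H$ preserves $L$, and $G_V$ contains a $t$-shift from $L$ to $L'$. Choose a subsurface $X$ with $E(X)\cap L_t=L$ that meets the strip of the shift in a $t$-ray. If $t$ is an orbit, then
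\[h\mapsto\mu_t\big(E(hX)\setminus E(X)\big)-\mu_t\big(E(X)\setminus E(hX)\big)\]
is a homomorphism $H\to\Z$ taking the value $\pm1$ on the shift.

If $t$ is the handle type, let $\Lambda$ be the image of $H_1(X;\Q)$ in the quotient of $H_1(S;\Q)$ by the radical of the intersection form. Planar subsurfaces have finite-dimensional image there, and $X$ and $hX$ differ by compact and planar subsurfaces. So $\Lambda_h=\Lambda\cap h\Lambda$ has finite codimension in both $\Lambda$ and $h\Lambda$. The index $\dim(h\Lambda/\Lambda_h)-\dim(\Lambda/\Lambda_h)$ is a homomorphism $H\to\Z$ taking the value $\pm2$ on the shift. Both cases contradict $G_V\subset[H,H]$.

\p{Condition (vi)} Suppose that distinct boundary ends $x_n$, with $x_n$ isolated in $L_{t_n}$, converge to a planar end $x$. The limit set of a nondiscrete orbit is perfect, so $t_n$ is a discrete orbit for large $n$. Choose $K$ as in Lemma \ref{pieces}, so large that the component $P$ of $S\sm K$ containing $x$ is planar and $E(P)$ has the property in (iii). Then $L_{t_n}\cap E(P)=\{x_n\}$ for large $n$.

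Fix large $m\neq n$. A cap $D\subset P$ contains finitely many ends of types $t_m$ and $t_n$. Filling in the other ends sends $G_D$ to a braid group. The total linking number between the strands of type $t_m$ and those of type $t_n$ defines a homomorphism $\ell\colon\Gamma_P\to\Z$.

Choose $K'$ such that $P\sm K'$ is a union of pieces, none of which contains both types. By isotopy extension, $\Gamma_P\cap G_{P\sm K'}=\Gamma_{P\sm K'}$, and $\ell$ vanishes on this group. So $\ell$ is continuous. By Lemma \ref{dense} it extends to $G_P$, and then by projection to the open subgroup $H=G_{S\sm K}$. It is nonzero on the twist about a cap containing exactly one end of each of the two types. For large $m$ and $n$, such a cap lies in any given neighborhood of $x$. This contradicts $(\dagger)$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Proposition \ref{steinhaus}, conditions (i)--(vi) imply that $G$ is Steinhaus. This implies automatic continuity, which implies the small index property. By Lemma \ref{baire}, the small index property implies that every open subgroup has countable abelianization. By Proposition \ref{necessary}, this implies (i)--(vi).
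\end{proof}

\subsection{Consequences}\label{extra}

\p{The earlier classifications} Let $G=\PMCG(S)$, so that orbits are points. Conditions (i) and (ii) say that the interior ends are finitely many punctures. Condition (iii) says that finitely many ends are accumulated by genus. Conditions (v) and (vi) are then automatic. Together with (iv), these are the surfaces of \cite[Theorem A]{Dickmann}; see Section 2 of that paper for their description as connected sums.

Now let $G=\MCG(S)$ with $S$ stable and without boundary. If $V$ is a stable neighborhood of $x$, every orbit meeting $V\setminus\{x\}$ accumulates at $x$. So (ii) and (iii) hold, and only the telescoping condition (i) remains, as in \cite[Theorem A]{BDR}.

A simple case covered by neither result is the full mapping class group of a closed half-plane with an infinite closed discrete set of interior points removed. It satisfies (i)--(vi).

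\begin{proof}[Proof of Corollary \ref{unstable}]
Let $Y_0^1,\dots,Y_0^4$ be four labeled one-point spaces, each point being called an apex. Given $Y_n^1,\dots,Y_n^4$ and $i<j$, let $Y_n^{ij}$ be the one-point compactification of a disjoint union of countably infinitely many copies of each of $Y_n^i$ and $Y_n^j$. Its apex is the added point. Let $Y_{n+1}^1,\dots,Y_{n+1}^4$ be $Y_n^{13},Y_n^{14},Y_n^{23},Y_n^{24}$. Let $Y=\{\infty\}\cup\bigsqcup_nY_n^{12}$ be a one-point compactification. Write $y_n$ for the apex of $Y_n^{12}$, and $T_n^i\subset Y$ for the set of apexes of the copies of $Y_n^i$.

Let $C$ be the Cantor set. By \cite{Richards}, there is a surface $S$ without boundary whose end space consists of $Y\times C$ and a set of punctures, such that the punctures accumulate exactly on $\overline{T_0^1\cup T_0^2}\times C$ and genus accumulates exactly on $\overline{T_0^1\cup T_0^3}\times C$. Take $G=\MCG(S)$.

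Each set $\{y\}\times C$ lies in one orbit, and so does each $T_0^i\times C$. Thus the punctures form the only discrete orbit, and (i) and (ii) hold. The limit set of each discrete type is a union of two orbit closures. We get (iii) by choosing $V$ to miss those of the closures that do not contain $x$. So $G$ has automatic continuity.

The sets $T_0^i\times C$ are invariant. Indeed, their union is the set where membership in both limit sets is locally constant on $Y\times C$, and that membership determines $i$. The points lying in the closures of exactly two of $T_n^1,\dots,T_n^4$ are the apexes of the copies of the corresponding $Y_n^{ij}$. By induction, every $T_n^i\times C$ and every $\{y_n\}\times C$ is invariant. Any neighborhood of an end in $\{\infty\}\times C$ meets some $\{y_n\}\times C$ that a smaller neighborhood misses. Hence $S$ is not stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stone}]
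Let $S$ be the complement of a copy of $C\times D$ in the sphere, with the sets $C\times\{d\}$ as colors. The orbits are these Cantor sets, and there is no genus or boundary. So (i)--(vi) hold. The group in the statement is a continuous Polish quotient of $G$, and automatic continuity passes to such quotients.
\end{proof}

If every end in the last example is instead accumulated by genus, then (iii) fails along $C\times\{0\}$, and $G$ does not have automatic continuity. So, in contrast to the stable case, it is not enough that every orbit be a Cantor set.

\end{document}
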